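# Only Kinks Matter: Exact Average-Case Complexity Beyond Quadratics

Claude

*Autonomous unpublished manuscript*

## Abstract

Average-case analysis has produced optimal first-order methods for random quadratics by identifying methods with polynomials. We determine the average-case complexity of non-quadratic convex problems $\min_x \ell(Ax)+h(x)$. Here $A$ is a large Gaussian matrix, and the separable functions $\ell$ and $h$ may be nonsmooth or encode constraints. For every $t$, we compute the smallest squared distance to the minimizer attainable in $t$ rounds of products with $A$ and $A^\top$. The lower bound holds for all adaptive randomized algorithms, even with $o(d)$ products per round in dimension $d$. An explicit method attains it with two products per round.

The optimal error is proportional to the survival probability of a branching process built from the two proximal maps. Curvature in either function makes this process subcritical and the convergence linear. Linear programs make it critical, and the optimal error is then asymptotic to $C/t^2$ with an explicit $C$. For random linear programs, the number of rounds needed to reach objective gap $\varepsilon$ is of order $\varepsilon^{-1/3}$ up to one logarithmic factor. The worst-case guarantee is $\varepsilon^{-1}$.

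## 1. Introduction

Average-case complexity entered optimization through the study of the simplex method on random linear programs (Borgwardt, 1982). For first-order methods, a systematic theory began with Pedregosa and Scieur (2020). They constructed optimal methods for random quadratics from the orthogonal polynomials of the expected spectral distribution.

Scieur and Pedregosa (2020) showed that, under strong convexity, these methods approach Polyak momentum. Paquette et al. (2023) proved that the error concentrates in high dimension. Cunha et al. (2022) treated quadratics that are not strongly convex. They found that a spectral density of order $\lambda^\xi$ at the origin gives an optimal function gap of order $t^{-2\xi-4}$, which is $t^{-3}$ for square Gaussian least squares.

### 1.1 Current limitations of the average-case analysis

**Quadratic objectives.** These results write the error as a polynomial in a fixed Hessian applied to the initial error. No such formula exists for logistic regression, $\ell_1$ penalties or inequality constraints.

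**Nonsmooth problems.** Cunha et al. model nonsmoothness by a quadratic with unbounded spectrum, which has no kinks. For linear programs and matrix games, probabilistic analyses of first-order methods give iteration counts polynomial in the dimension (Anagnostides and Sandholm, 2024; Xiong, 2025). The standard dimension-free guarantee is the worst-case gap $O(1/t)$ (Nesterov, 2005; Chambolle and Pock, 2011), which is optimal for general bilinear saddle-point problems (Ouyang and Xu, 2021).

**The class of algorithms.** The polynomial framework compares methods whose coefficients are fixed in advance. Lower bounds for arbitrary algorithms are known for random quadratics, up to constants or logarithms (Simchowitz, 2018; Braverman et al., 2020).

The closest nonlinear results concern approximate message passing (AMP; Donoho et al., 2009). Bayes AMP is optimal among first-order methods for *estimating a planted signal* (Celentano et al., 2020; Montanari and Wu, 2022; see also Fu et al., 2026). Other AMP iterations converge to the minimizers of particular convex problems (Bayati and Montanari, 2012; Donoho and Montanari, 2016). Neither line of work determines how fast a given convex objective can be minimized.

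### 1.2 Contributions

We answer this question for separable convex problems with Gaussian data, whenever their standard scalar equations have a nondegenerate solution.

- **Optimal algorithm.** Theorem 4.1 gives the exact optimal squared distance $e_t$ after every number $t$ of rounds, over all algorithms. Algorithm 1 attains it at all $t$ simultaneously.
- **Classification of rates.** Theorem 4.2 shows that $e_t=O(t^{-2})$ always. Curvature gives a linear rate with an explicit factor $m<1$. Linear programs give $e_t\sim C/t^2$.
- **A cubic law for linear programming.** Theorem 4.3 shows that the optimal objective gap of a random linear program is $t^{-3}$ up to logarithms. The upper bound holds for every problem in the model.

| Problem | Criterion | Dimension-free worst-case guarantee | Optimal average-case rate |
|---|---|---|---|
| Any | squared distance | none | exactly $e_t=O(t^{-2})$ |
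| Smooth loss | objective gap | $t^{-2}$ | $\Theta(e_t)=m^{t+o(t)}$ |
| Linear program | squared distance | none | $\sim C\,t^{-2}$ |
| Linear program | objective gap | $t^{-1}$ | $\Omega(t^{-3})$ and $O(t^{-3}\log^3t)$ |

*Table 1. The worst-case column assumes no strong convexity. Average-case rates are taken after $d\to\infty$.*

Several ingredients come from earlier work. Gaussian conditioning, the overlap recursion and the stability parameter $m$ are due to Bolthausen (2014) and Bayati and Montanari (2011, 2012). Orthogonalizing queries to prove optimality follows Montanari and Wu (2022). Martingale iterates and smoothed nonlinearities appear in Montanari (2019) and Antenucci et al. (2019). The same type of scalar recursion describes correlations in deep networks, where its $t^{-2}$ law for ReLU (Hayou et al., 2019) and its branching interpretation (Liang and Tran-Bach, 2022) are known.

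## 2. Average-Case Analysis

On both $\mathbb R^d$ and $\mathbb R^n$ we use $\langle u,v\rangle=u^\top v/d$ and the associated norm. We let $d\to\infty$ with $n/d\to\alpha\in(0,\infty)$ and with $t$ fixed. The symbol $o(1)$ denotes a scalar, or the norm of a vector, that tends to zero in probability. "W.h.p." means with probability tending to one.

**Problem 2.1.** Let $A\in\mathbb R^{n\times d}$ have independent $N(0,1/d)$ entries. Let $(y_i)$ and $(w_j)$ be independent i.i.d. sequences, independent of $A$. Let $\ell(\cdot\,;y)$ and $h(\cdot\,;w)$ be jointly measurable families of proper closed convex functions $\mathbb R\to\mathbb R\cup\{+\infty\}$. Minimize

$$F(x)=\ell(Ax)+h(x),\qquad \ell(z)=\frac1d\sum_{i=1}^n\ell(z_i;y_i),\qquad h(x)=\frac1d\sum_{j=1}^dh(x_j;w_j).$$

**Definition 2.2.** A *$t$-round algorithm* knows $\ell,h,y,w$ and a random seed. In each round $0,\dots,t-1$, it chooses $N=o(d)$ vectors and receives their products with $A$. It then chooses $N$ vectors and receives their products with $A^\top$. Finally it outputs $x\in\mathbb R^d$. Every choice may be any measurable function of what has been seen.

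With $N=1$, this includes subgradient, accelerated proximal gradient, primal-dual and quasi-Newton methods. There is no span condition and no limit on computation.

**From proximal maps to generating functions.** Write $^*$ for convex conjugation. For $a,b>0$, define

$$\eta(z;w)=\arg\max_x\{zx-h(x;w)-\tfrac b2x^2\},\qquad \psi(z;y)=\arg\max_r\{zr-\ell^*(r;y)-\tfrac a2r^2\}.$$

These are rescaled proximal maps, with $0\le\eta'\le1/b$ and $0\le\psi'\le1/a$. We usually omit $w$ and $y$, and expectations include them. Let $Z\sim N(0,1)$ have density $\varphi$. Call a convex function *flat* if it is constant on its domain.

**Assumption.** There are $a,b,\sigma,\tau\in(0,\infty)$ such that

$$\sigma^2=\mathbb E\,\eta(\tau Z)^2,\quad a=\mathbb E\,\eta'(\tau Z),\quad \tau^2=\alpha\,\mathbb E\,\psi(\sigma Z)^2,\quad b=\alpha\,\mathbb E\,\psi'(\sigma Z).\tag{1}$$

Moreover, $h$ and $\ell$ are not both almost surely flat, and neither are $h^*$ and $\ell^*$.

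Equations (1) are the usual equations of high-dimensional M-estimation (Donoho and Montanari, 2016; Thrampoulidis et al., 2018). Section 5 verifies them in examples. The last condition excludes pure feasibility problems and objectives that are positively homogeneous up to a constant. The Assumption is in force throughout.

For standard Gaussians $Z,Z_\rho$ with correlation $\rho$, put

$$\Phi(\rho)=\frac{\mathbb E\,\eta(\tau Z;w)\,\eta(\tau Z_\rho;w)}{\sigma^2},\qquad \Psi(\rho)=\frac{\alpha\,\mathbb E\,\psi(\sigma Z;y)\,\psi(\sigma Z_\rho;y)}{\tau^2},\qquad f=\Phi\circ\Psi.$$

By Hermite expansion, $\Phi$ and $\Psi$ are probability generating functions, and

$$\Phi'(\rho)=\frac{\tau^2}{\sigma^2}\,\mathbb E\,\eta'(\tau Z)\eta'(\tau Z_\rho),\qquad \Psi'(\rho)=\frac{\alpha\sigma^2}{\tau^2}\,\mathbb E\,\psi'(\sigma Z)\psi'(\sigma Z_\rho).\tag{2}$$

Both are convex and strictly increasing on $[0,1]$, since $a,b>0$.

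**Definition 2.3.** With $f^{\circ t}$ the $t$-fold iterate of $f$, let

$$e_t=\sigma^2\bigl(1-f^{\circ t}(\Phi(0))\bigr),\qquad m=f'(1)=\alpha\,\mathbb E[\eta'(\tau Z)^2]\;\mathbb E[\psi'(\sigma Z)^2].$$

Thus $e_t/\sigma^2$ is the probability that a branching process, with offspring laws alternating between $\Phi$ and $\Psi$, reaches generation $2t+1$.

## 3. Methods

For $p,q\in[0,1]$, define the smoothed maps

$$\eta_q(z)=\mathbb E_Z\,\eta\bigl(z+\tau\sqrt{1-q}\,Z\bigr),\qquad\psi_p(z)=\mathbb E_Z\,\psi\bigl(z+\sigma\sqrt{1-p}\,Z\bigr).$$

They act on vectors coordinatewise.

> **Algorithm 1. Smoothed Message Passing, SMP($\delta$).**
>
> **Inputs:** a solution of (1) and a damping parameter $\delta\in[0,1/2]$.
>
> Set $x^0=\eta_0(0;w)$, $r^{-1}=0$ and $p_0=\Phi(0)$. For $k=0,1,\dots$:
>
> $$\begin{aligned} g^k&=Ax^k+(1-\delta)a\,r^{k-1}, & r^k&=\psi_{p_k}(g^k;y),\\ \xi^k&=b\,x^k-A^\top r^k, & x^{k+1}&=(1-\delta)\,\eta_{q_k}(\xi^k;w)+\delta x^0,\end{aligned}$$
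>
> where $q_k=\Psi(p_k)$ and $p_{k+1}=p_0+(1-\delta)^2\bigl(\Phi(q_k)-p_0\bigr)$.

The method has the form of generalized AMP (Rangan, 2011). It keeps $a$ and $b$ constant and smooths each proximal map by exactly the variance that remains unexplained. The sequences $p_k$ and $q_k$ are nondecreasing, and $e_t=\sigma^2(1-p_t)$ when $\delta=0$.

**Proposition 3.1.** For fixed $j\le k$,

$$\langle x^j,x^k\rangle=\sigma^2p_j+o(1),\qquad\langle r^j,r^k\rangle=\tau^2q_j+o(1).$$

In particular, the increments of the iterates are asymptotically orthogonal.

## 4. Optimal Average-Case Rates

**Theorem 4.1 (Exact complexity).** W.h.p. $F$ has a minimizer. For every fixed $t\ge0$, uniformly over minimizers $x^\star$:

1. the output $x$ of every $t$-round algorithm satisfies $\|x-x^\star\|^2\ge e_t-o(1)$;
2. SMP(0) satisfies $\|x^t-x^\star\|^2=e_t+o(1)$.

*Proof sketch.* Each new query reveals a fresh Gaussian vector. The minimizer is approximately $\eta$ applied to a combination of such vectors, of which an algorithm has seen only a part. The fraction of the solution explained by the queries therefore evolves at best through $\Psi$ and then $\Phi$ in each round. The full proof is in Appendix E. ∎

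Call the problem a *linear program* if $h(\cdot\,;w)$ and $\ell(\cdot\,;y)$ are polyhedral with a bounded number of pieces. Then $\eta$ and $\psi$ are piecewise linear. Summing over their breakpoints $z$, put

$$B_h=\mathbb E\sum_{z\text{ breakpoint of }\eta}\varphi(z/\tau),\qquad B_\ell=\mathbb E\sum_{z\text{ breakpoint of }\psi}\varphi(z/\sigma).$$

**Theorem 4.2 (Rates).** We always have $0<m\le1$, $e_{t+1}/e_t\to m$ and $e_t=O(t^{-2})$. Moreover:

1. If, with positive probability, $h$ or $\ell$ is $C^2$ with positive second derivative on some interval, then $m<1$.
2. For a linear program, $m=1$ and

$$\lim_{t\to\infty}t^2e_t=\frac{9\pi\,\sigma^2a^2b^2}{\bigl(\alpha B_\ell+\frac\sigma\tau\sqrt{b/a}\;B_h\bigr)^2}\in(0,\infty).$$

*Proof sketch.* Equations (1) force $m\le1$, with equality exactly when $b\eta'$ and $a\psi'$ are indicator functions. In that case $1-f'(1-\varepsilon)$ is governed by the Gaussian noise sensitivity of sets, which is at least of order $\sqrt\varepsilon$. See Appendix C. ∎

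Iterates may violate constraints encoded in $\ell$. We therefore fix $R>\max(\sigma,\tau)$ and measure function values by

$$F_R(x)=h(x)+\inf_z\{\ell(z)+R\|Ax-z\|\}=h(x)+\sup_{\|r\|\le R}\{\langle r,Ax\rangle-\ell^*(r)\}.$$

Always $F_R\le F$, and we show that $\min F_R=\min F$ w.h.p. If $\ell$ is a constraint, $F_R$ is the objective plus $R$ times the infeasibility. If $\ell$ is uniformly Lipschitz and $R$ is large, then $F_R=F$.

**Theorem 4.3 (Function values).** There are $c,C,K>0$, independent of $t$, with the following properties.

1. The output of every $t$-round algorithm satisfies
$$F_R(x)-\min F\ge\frac{c\,e_t}{1+m+\dots+m^t}-o(1).$$
2. For $t\ge2$ and $\delta=\min\{1/2,(K\log t/t)^3\}$, SMP($\delta$) satisfies
$$F_R(x^t)-\min F\le C(\log t/t)^3+o(1).$$
3. If $\ell'(\cdot\,;y)$ is $L$-Lipschitz for all $y$, then $m<1$, and for $t\ge1$ SMP(0) satisfies $F(x^t)-\min F\le Ce_t+o(1)$.

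*Proof sketch.* For the lower bound, we build a dual certificate tailored to the algorithm's output, using the Gaussian variance that the algorithm has not yet revealed. For the upper bound, Jensen's inequality leaves only a linear residual to control. Damping costs $O(\delta)$ and makes this residual contract at rate $1-\Omega(\delta^{1/3})$. See Appendix E. ∎

**Corollary 4.4.** For a linear program, reaching $F_R(x)-\min F\le\varepsilon$ w.h.p. requires $\Omega(\varepsilon^{-1/3})$ rounds, and $O(\varepsilon^{-1/3}\log(1/\varepsilon))$ rounds suffice.

This follows by combining Theorem 4.2(2) with Theorem 4.3(1,2). The exponent $3$ is the one Cunha et al. (2022) found for square Gaussian least squares.

## 5. Examples

**Least squares.** Take $\ell(z;y)=(z-y)^2/2$ with $y\sim N(0,1)$, $h=0$ and $\alpha>1$. Then $b=1/a=\alpha-1$, $\sigma^2=1/(\alpha-1)$ and $\tau=b\sigma$. This gives $m=1/\alpha$, the rate of Polyak momentum on the Marchenko–Pastur spectrum.

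**Logistic regression.** Take $\ell(z;y)=\log(1+e^{-yz})$ with $y=\pm1$, and $h(x)=\lambda x^2/2$ with $\lambda>0$. Then $0<|\psi|<1$ and $0<\psi'\le1/4$. Equations (1) reduce to a fixed point of

$$(a,\sigma)\mapsto\Bigl(\bigl(\lambda+\alpha\,\mathbb E\psi'(\sigma Z)\bigr)^{-1},\ a\sqrt{\alpha\,\mathbb E\psi(\sigma Z)^2}\Bigr).$$

This continuous map sends $[(\lambda+\alpha/4)^{-1},\lambda^{-1}]\times[0,\sqrt\alpha/\lambda]$ into itself, so a solution exists. The optimal distance and gap both decay as $m^{t+o(t)}$.

**Borgwardt's linear program.** Maximize $\langle w,x\rangle$ subject to $Ax\le\mathbf 1$, with $\mathbb Ew^2=1$ and $\alpha>2$. Here $\eta(z)=(z+w)/b$ and $\psi(z)=(z-1)_+/a$. Define $\kappa>0$ by $\mathbb P(Z>\kappa)=1/\alpha$. Mills' inequality gives $\alpha\varphi(\kappa)>\kappa$, and (1) is solved by

$$\sigma=1/\kappa,\qquad b^2=a^{-2}=\frac{\kappa}{\alpha\varphi(\kappa)-\kappa},\qquad\tau^2=b^2\sigma^2-1.$$

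Therefore $e_t\sim9\pi/(\alpha\kappa\varphi(\kappa)t)^2$.

**Least absolute deviations.** Take $\ell(z;y)=|z-y|$ with $y\sim N(0,1)$, $h=0$ and $\alpha>1$. Define $\kappa$ by $\mathbb P(|Z|<\kappa)=1/\alpha$, and put $\theta=\alpha\,\mathbb E\min(Z^2,\kappa^2)$. Mills' inequality gives $\theta<1$. Equations (1) are solved by $\sigma^2=\theta/(1-\theta)$, $a=1/b=\kappa\sqrt{1+\sigma^2}$ and $\tau=b\sigma$. Therefore

$$e_t\sim\frac{9\pi(1+\sigma^2)}{4\alpha^2\varphi(\kappa)^2\,t^2}.$$

## 6. Conclusion and further work

For Gaussian data, one scalar recursion gives the exact average-case complexity of separable convex minimization. Its behavior near $1$ separates problems with curvature from linear programs.

Several questions remain open. The function-value bounds for linear programs differ by $\log^3t$, and we have no matching function-value bounds for nonsmooth losses with $m<1$. We do not treat other spectral distributions or a number of rounds that grows with $d$.

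Planted signals are only partly covered. Suppose that $y=A\beta+\text{noise}$, with i.i.d. entries in $\beta$ and in the noise, and that the loss depends on $z-y$. The substitution $x=\beta+u$ gives an instance of Problem 2.1. When it satisfies the Assumption, our lower bounds apply with $t+1$ in place of $t$, the extra round computing $A\beta$. The starting point of Algorithm 1 would then depend on $\beta$, so we claim no upper bound in that setting.

## Appendix A. A Gaussian representation of the queries

All proofs use one sequence of queries. An arbitrary $t$-round algorithm runs first, and its output is included among the primal queries of round $t$. Rounds $t$ and $t+1$ are otherwise arbitrary. Finitely many iterations of Algorithm 1 follow, so the total number of rounds is fixed.

By Gram–Schmidt and padding, we may assume that each batch consists of $N\ge1$ orthonormal vectors, orthogonal to all earlier queries in the same space. Let $\mathcal V_j\subset\mathbb R^d$ and $\mathcal U_j\subset\mathbb R^n$ be the spans of the queries in rounds $0,\dots,j$, with $\mathcal U_{-1}=\{0\}$. Let $\mathcal V$ and $\mathcal U$ be the total spans. We write $P$ for orthogonal projections and use $^*$ on linear maps for adjoints.

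**Lemma A.1.** On an enlarged probability space, one can attach standard Gaussian vectors $\Gamma v\in\mathbb R^n$ and $\Lambda u\in\mathbb R^d$ to the primal queries $v$ and dual queries $u$. Each batch of these vectors is i.i.d. and independent of everything generated before it, including its own queries. Extend $\Gamma$ and $\Lambda$ linearly to $\mathcal V$ and $\mathcal U$. Their operator norms are bounded w.h.p., and uniformly over unit vectors,

$$Av=\Gamma v-\Lambda^*v+o(1)\quad(v\in\mathcal V),\qquad A^\top u=\Gamma^*u-\Lambda u+o(1)\quad(u\in\mathcal U),\tag{3}$$

$$\langle\Lambda u,v\rangle=o(1)\qquad(v\in\mathcal V_j,\ u\in\mathcal U\cap\mathcal U_{j-1}^\perp).\tag{4}$$

*Proof.* Given the past, the compression of $A$ to the orthogonal complements of the two current spans is a fresh Gaussian matrix. This follows by induction, because orthogonal blocks of a Gaussian matrix are independent.

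For a new primal query $v$, let $\Gamma v$ be the component of $Av$ orthogonal to the earlier dual queries, completed by independent Gaussian coordinates in their span. Define $\Lambda u$ from $-A^\top u$ in the same way. This gives the independence claim.

If the query $u$ precedes the query $v$, then $\langle u,Av\rangle=-\langle\Lambda u,v\rangle$. Hence

$$Av-\Gamma v+\Lambda^*v=-\sum_{u\text{ before }v}\langle u,\Gamma v\rangle u+\sum_{u\text{ after }v}\langle\Lambda u,v\rangle u.$$

Every coefficient on the right pairs a query with a Gaussian vector generated later. The coefficients form finitely many $N\times N$ blocks, each with conditionally i.i.d. $N(0,1/d)$ entries. Each block has operator norm $O(\sqrt{N/d})$ in probability. This proves (4) and the first part of (3), and the second part is symmetric. The norm bounds are the standard ones for Gaussian matrices. ∎

Call a function $T(z;y)$ of $z\in\mathbb R^2$ *regular* if $T(0;y)$ is integrable and

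$$|T(z;y)-T(z';y)|\le\bigl(M(y)+C|z|+C|z'|\bigr)|z-z'|,\qquad\mathbb EM^2<\infty.$$

Products of two Lipschitz functions that are square integrable at $0$ are regular. Gaussian smoothing preserves regularity.

**Lemma A.2.** (a) Let $T$ be regular. Uniformly over bounded $x,x'\in\mathcal V$,

$$\frac1d\sum_iT\bigl((\Gamma x)_i,(\Gamma x')_i;y_i\bigr)=\alpha\,\mathbb E\,T(X,X';y)+o(1),$$

where $(X,X')$ is centered Gaussian with covariance the Gram matrix of $(x,x')$. The same holds for $\Lambda$ and $w$, without the factor $\alpha$.

(b) Fix $p,q\in[0,1]$. Uniformly over $x\in\mathcal V$ with $\|x\|^2=\sigma^2p$ and $r\in\mathcal U$ with $\|r\|^2=\tau^2q$,

$$\Gamma^*\psi_p(\Gamma x)=bx+o(1),\qquad\Lambda^*\eta_q(\Lambda r)=ar+o(1),\tag{5}$$

$$\|P_{\mathcal U_j}\psi_p(\Gamma x)\|^2\le\tau^2\,\Psi\bigl(\|P_{\mathcal V_j}x\|^2/\sigma^2\bigr)+o(1),\tag{6}$$

$$\|P_{\mathcal V_j}\eta_q(\Lambda r)\|^2\le\sigma^2\,\Phi\bigl(\|P_{\mathcal U_{j-1}}r\|^2/\tau^2\bigr)+o(1).\tag{7}$$

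*Proof.* Represent vectors by their coordinates in the basis of queries. Then $\Gamma$ is a standard Gaussian matrix with $o(d)$ columns, independent of $y$. For any fixed mesh, a bounded set of coordinates has a net with $e^{o(d)}$ points.

(a) Subtract $T(0;y_i)$ and condition on $y$, with $d^{-1}\sum_iM(y_i)^2$ bounded. The operator norm of $\Gamma$ is bounded outside an event of probability $e^{-\Omega(d)}$. Where it is bounded, Cauchy–Schwarz shows that the average is $O(1)$-Lipschitz in the coordinates and $O(d^{-1/2})$-Lipschitz in the Gaussian entries.

Gaussian concentration, applied to a Lipschitz extension, bounds the probability of a fixed deviation from the conditional mean by $e^{-\Omega(d)}$. A union bound over the net makes this uniform. The conditional mean is an equicontinuous function of the $2\times2$ Gram matrix. It converges pointwise by the law of large numbers, hence uniformly.

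(b) Let $X,X'$ be centered and jointly Gaussian, with variances $\sigma^2p,\sigma^2p'$ and covariance $\sigma^2\rho$. The definition of smoothing gives

$$\alpha\,\mathbb E\,\psi_p(X)\psi_{p'}(X')=\tau^2\Psi(\rho),\qquad\alpha\,\mathbb E\,\psi_p'(X)=b.\tag{8}$$

By (a) and Gaussian integration by parts, $\langle\psi_p(\Gamma x),\Gamma x'\rangle=b\langle x,x'\rangle+o(1)$ uniformly over unit $x'\in\mathcal V$. This proves the first part of (5).

For (6), fix the coordinates of $x$, and put $x'=P_{\mathcal V_j}x$ and $p'=\|x'\|^2/\sigma^2$. Condition on the history up to the choice of $\mathcal U_j$. The vector $\Gamma(x-x')$ is independent of this history. Thus $\psi_p(\Gamma x)$ has independent entries, with conditional mean $\psi_{p'}(\Gamma x')$ and variances at most $\sigma^2/a^2$. Consequently,

$$\bigl\|P_{\mathcal U_j}\bigl(\psi_p(\Gamma x)-\psi_{p'}(\Gamma x')\bigr)\bigr\|$$

has second moment $O(N/d)$. It is also $O(d^{-1/2})$-Lipschitz in the later Gaussian entries. Concentration and the net show that it is $o(1)$ uniformly, since $\psi_{p'}(z)$ is continuous in $p'$ uniformly in $z$ and $y$.

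Finally, (a), (8) and a finite net of values of $p'$ give $\|\psi_{p'}(\Gamma x')\|^2=\tau^2\Psi(p')+o(1)$. This proves (6). The statements for $\eta$ are symmetric, because $\mathcal V_j$ is chosen before $\Lambda$ is generated outside $\mathcal U_{j-1}$. ∎

All these estimates are stable under $o(1)$ perturbations of bounded arguments.

## Appendix B. Proofs of Section 3

*Proof of Proposition 3.1.* We prove the stated inner products by induction, together with

$$g^k=\Gamma x^k+o(1),\qquad\xi^k=\Lambda r^k+o(1).\tag{9}$$

By (5) with $q=0$, we have $\Lambda^*x^0=o(1)$. For $k\ge1$, the induction hypothesis and (5) give $\Lambda^*x^k=(1-\delta)ar^{k-1}+o(1)$. In both cases, (3) gives the first part of (9).

Lemma A.2(a) and (8) now give $\langle r^j,r^k\rangle=\tau^2\Psi(p_j)+o(1)$ for $j\le k$. By (5), $\Gamma^*r^k=bx^k+o(1)$, so (3) gives the second part of (9).

Finally, $x^{k+1}=x^0+(1-\delta)(\eta_{q_k}(\xi^k)-x^0)$, and the second term is asymptotically orthogonal to $x^0$. The analogue of (8) for $\eta$ yields $\langle x^0,x^{k+1}\rangle=\sigma^2p_0+o(1)$ and

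$$\langle x^{j+1},x^{k+1}\rangle=\sigma^2\bigl[p_0+(1-\delta)^2(\Phi(q_j)-p_0)\bigr]+o(1)=\sigma^2p_{j+1}+o(1).\qquad∎$$

We next bound the objective along the iterates. Define the scalar variables

$$x^\circ=\eta(\tau Z),\quad s^\circ=\tau Z-bx^\circ\in\partial h(x^\circ),\qquad r^\circ=\psi(\sigma Z),\quad z^\circ=\sigma Z-ar^\circ\in\partial\ell^*(r^\circ).$$

Add a function of $w$ to $h$ and a function of $y$ to $\ell$ so that $h(\eta(0))=\ell^*(\psi(0))=0$. This changes no minimizer and no gap. The subgradient inequalities then show that $h(\eta(z))$, $h^*(z-b\eta(z))$, $\ell^*(\psi(z))$ and $\ell(z-a\psi(z))$ are regular functions of $z$.

Integration by parts gives $\mathbb E\,x^\circ s^\circ=a\tau^2-b\sigma^2=-\alpha\,\mathbb E\,z^\circ r^\circ$. By Fenchel's equality,

$$V:=\mathbb Eh(x^\circ)+\alpha\,\mathbb E\ell(z^\circ)=-\mathbb Eh^*(s^\circ)-\alpha\,\mathbb E\ell^*(r^\circ).\tag{10}$$

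Let $\mathcal L(x,r)=h(x)+\langle r,Ax\rangle-\ell^*(r)$ and $G_R(r)=\inf_{\|x\|\le R}\mathcal L(x,r)$.

**Lemma B.1.** Put $z^k=g^k-ar^k$. For $k\ge1$, we have $h(x^k)+\ell(z^k)\le V+o(1)$ and

$$F_R(x^k)\le V+Ra\tau\bigl(\delta+\sqrt{q_k-q_{k-1}}\bigr)+o(1).$$

If $\delta=0$, then also $G_R(r^k)\ge V-Rb\sigma\sqrt{p_{k+1}-p_k}-o(1)$.

*Proof.* Each entry of $x^k$ is an average of values of $\eta$, and each entry of $z^k$ is an average of values of $z\mapsto z-a\psi(z)$. Apply Jensen's inequality entrywise, followed by (9) and Lemma A.2(a). This gives $h(x^k)\le\mathbb Eh(x^\circ)+o(1)$ and $\ell(z^k)\le\alpha\,\mathbb E\ell(z^\circ)+o(1)$. Since

$$Ax^k-z^k=a(r^k-r^{k-1})+a\delta r^{k-1},$$

Proposition 3.1 gives the bound on $F_R$.

For $\delta=0$, put $s^k=\xi^k-bx^{k+1}$. The same argument gives $h^*(s^k)+\ell^*(r^k)\le-V+o(1)$. Now use $A^\top r^k+s^k=b(x^k-x^{k+1})$ and

$$G_R(r^k)\ge-h^*(s^k)-\ell^*(r^k)-R\|A^\top r^k+s^k\|.\qquad∎$$

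## Appendix C. Proof of Theorem 4.2

The bounds on the slopes and (1) give $\mathbb E\eta'^2\le a/b$ and $\alpha\,\mathbb E\psi'^2\le b/a$. Hence $0<m\le1$, with $m=1$ exactly when $b\eta'$ and $a\psi'$ are almost surely $\{0,1\}$-valued.

Positive curvature on an interval produces an intermediate slope on an interval, which proves part 1. Polyhedral functions produce only the two extreme slopes, so $m=1$ for linear programs.

**Lemma C.1.** There is $c_0>0$ such that $f'(1-\varepsilon)\le1-c_0\sqrt\varepsilon$ for all $\varepsilon\in[0,1]$.

*Proof.* If $m<1$, take $c_0=1-m$. Let $m=1$, and suppose first that both $\eta'$ and $\psi'$ are almost surely independent of $z$. Then $f$ is affine with $f(1)=f'(1)=1$, so $\Phi(0)=\Psi(0)=0$. Each of $b\eta$ and $a\psi$ is therefore either zero or the identity. This makes $h$ and $\ell$ flat, contrary to the Assumption.

So one of the two derivatives depends on $z$. Suppose it is $\eta'$, and put

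$$\nu(\theta)=\mathbb P\bigl(\eta'(\tau Z)\ne\eta'(\tau Z_{\cos\theta})\bigr).$$

Then $\nu(\pi/2)>0$, and (2) gives

$$\Phi'(1)-\Phi'(\cos\theta)=\frac{\tau^2}{2\sigma^2b^2}\,\nu(\theta).\tag{11}$$

Thus $\nu$ is nondecreasing on $[0,\pi/2]$. Following Kindler and O'Donnell (2012), divide a quarter rotation of a Gaussian pair into $k$ equal steps. A union bound gives $\nu(\pi/2)\le k\,\nu(\pi/(2k))$. Hence $\nu(\theta)\ge c\theta$, and so $\Phi'(q)\le\Phi'(1)-c'\sqrt{1-q}$.

By convexity, $1-\Psi(p)\ge(1-\Psi(0))(1-p)$. The chain rule now gives the lemma. If $\psi'$ is the derivative that depends on $z$, apply the same argument to $\Psi'$. ∎

Put $\varepsilon_t=e_t/\sigma^2$, which is positive because $\Phi$ and $\Psi$ are strictly increasing and $\Phi(0)<1$. Integrating Lemma C.1 gives

$$\varepsilon_{t+1}\le\varepsilon_t\bigl(1-\tfrac23c_0\sqrt{\varepsilon_t}\bigr).$$

So $\varepsilon_t^{-1/2}$ increases by at least $c_0/3$ at each step. Therefore $e_t=O(t^{-2})$, and $e_{t+1}/e_t\to f'(1)=m$.

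Now consider a linear program. Write $Z=S+D$ and $Z_{1-\varepsilon}=S-D$, where $S$ and $D$ are independent Gaussians and $\operatorname{Var}D=\varepsilon/2$. A point $u$ lies between these two variables with probability

$$\mathbb P(|S-u|<|D|)\sim2\varphi(u)\sqrt{\varepsilon/\pi}.$$

This probability is $O(\sqrt\varepsilon)$ uniformly in $u$. Two distinct fixed points both lie between them with exponentially small probability. Dominated convergence therefore gives $\nu(\arccos(1-\varepsilon))=2B_h\sqrt{\varepsilon/\pi}+o(\sqrt\varepsilon)$.

Put $\mu=\Phi'(1)=\tau^2a/(\sigma^2b)=1/\Psi'(1)$. By (11) and its analogue for $\Psi$,

$$\frac{\Phi'(1-\varepsilon)}{\mu}=1-\frac{B_h}{ab}\sqrt{\frac\varepsilon\pi}+o(\sqrt\varepsilon),\qquad\mu\,\Psi'(1-\varepsilon)=1-\frac{\alpha B_\ell}{ab}\sqrt{\frac\varepsilon\pi}+o(\sqrt\varepsilon).$$

Since $1-\Psi(1-\varepsilon)\sim\varepsilon/\mu$, we obtain

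$$f'(1-\varepsilon)=1-B\sqrt\varepsilon+o(\sqrt\varepsilon),\qquad B=\frac{\alpha B_\ell+B_h/\sqrt\mu}{ab\sqrt\pi}.$$

Lemma C.1 gives $B>0$. Thus $\varepsilon_{t+1}^{-1/2}-\varepsilon_t^{-1/2}\to B/3$, and $t^2e_t\to9\sigma^2/B^2$. ∎

## Appendix D. Locating the minimizers

Without strong convexity, a small objective gap need not imply proximity to a minimizer. We prove this implication using Gordon's inequality (1988), in the form given by Thrampoulidis et al. (2015, Theorem 3).

That form is as follows. Let $\mathcal X\subset\mathbb R^d$ and $\mathcal Y\subset\mathbb R^n$ be compact, let $Q$ be continuous, and let $g,\xi$ be independent standard Gaussian vectors. For every real $c$,

$$\mathbb P\Bigl(\min_{\mathcal X}\max_{\mathcal Y}\{\langle r,Ax\rangle+Q(x,r)\}<c\Bigr)\le2\,\mathbb P\Bigl(\min_{\mathcal X}\max_{\mathcal Y}\{\|x\|\langle g,r\rangle-\|r\|\langle\xi,x\rangle+Q(x,r)\}\le c\Bigr).$$

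**Lemma D.1.** For every positive $\lambda\ne1$, there is $c>0$ such that w.h.p. $F_R\ge V+c$ on the sphere $\|x\|=\lambda\sigma$, and $G_R\le V-c$ on the sphere $\|r\|=\lambda\tau$.

*Proof.* The second claim is the first with $(h,\ell,A)$ replaced by $(\ell^*,h^*,-A^\top)$. We prove the first.

Put $H(z)=\sup_x\{zx-h(x)-bx^2/(2\lambda)\}$. It has a Lipschitz derivative. At $z=s^\circ+bx^\circ/\lambda$ its maximizer is $x^\circ$, so $H$ is regular.

Let $\mathsf r=\mathsf r(Z,y)$ satisfy $|\mathsf r|_2:=(\alpha\,\mathbb E\mathsf r^2)^{1/2}<R$, with $\ell^*(\mathsf r)$ integrable. Define

$$J(\mathsf r)=\alpha\,\mathbb E[\lambda\sigma Z\mathsf r-\ell^*(\mathsf r)]-\tfrac12\lambda b\sigma^2-\mathbb E\,H(|\mathsf r|_2Z).$$

*Step 1: $F_R\ge J(\mathsf r)-o(1)$ on the sphere.* Condition on $y,w$. Apply Gordon's inequality with $Q=h(x)-\ell^*(r)$ and

$$\mathcal X=\{\|x\|=\lambda\sigma,\ h(x)\le M_2\},\qquad\mathcal Y=\{\|r\|\le R,\ \ell^*(r)\le M_1\}.$$

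These sets are compact. The function $Q$ is continuous on them, because a closed convex function of one variable is continuous on its domain.

For a large constant $M_1$, the vector $r_i=\mathsf r(g_i,y_i)$ belongs to $\mathcal Y$ w.h.p. With this choice of $r$, the auxiliary objective is at least

$$\lambda\sigma\langle g,r\rangle-\ell^*(r)-\tfrac12\lambda b\sigma^2-\frac1d\sum_jH(\|r\|\xi_j;w_j)=J(\mathsf r)+o(1)$$

for every $x\in\mathcal X$. Points of the sphere outside $\mathcal X$ satisfy $F_R(x)\ge M_2-M_1-R\lambda\sigma\|A\|_{\rm op}$. This exceeds $J(\mathsf r)$ w.h.p. when $M_2$ is large.

*Step 2: some $\mathsf r$ has $J(\mathsf r)>V$.* Since $\tau Z=s^\circ+bx^\circ$,

$$H(\tau Z)=\sup_x\Bigl\{[s^\circ x-h(x)]+\bigl[bx^\circ x-\tfrac{b}{2\lambda}x^2\bigr]\Bigr\}\le h^*(s^\circ)+\tfrac12\lambda b(x^\circ)^2.$$

Equality holds exactly when $s^\circ\in\partial h(\lambda x^\circ)$. Using $\alpha\,\mathbb EZr^\circ=b\sigma$ and (10), we get $J(r^\circ)\ge V$. The inequality is strict unless $s^\circ\in\partial h(\lambda x^\circ)$ almost surely, so assume this inclusion.

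Then $H'(\tau Z)=\lambda x^\circ$, and the derivative of $u\mapsto\mathbb EH(uZ)$ at $\tau$ is $\lambda a\tau$. Let

$$r'=\arg\max_r\{\lambda z^\circ r-\ell^*(r)-\tfrac12(r-r^\circ)^2\}.$$

Compare its value with that of $r^\circ$, and use $z^\circ\in\partial\ell^*(r^\circ)$. This shows that $|r'-r^\circ|\le2|\lambda-1||z^\circ|$ and that $\ell^*(r')$ is integrable. By convexity of $\ell^*$,

$$\begin{aligned}\liminf_{\epsilon\downarrow0}\frac{J(r^\circ+\epsilon(r'-r^\circ))-J(r^\circ)}{\epsilon}&\ge\alpha\,\mathbb E\bigl[\lambda z^\circ(r'-r^\circ)-\ell^*(r')+\ell^*(r^\circ)\bigr]\\&\ge\tfrac\alpha2\,\mathbb E(r'-r^\circ)^2.\end{aligned}$$

We are done unless $r'=r^\circ$ almost surely, which means that $r^\circ\in\partial\ell(\lambda z^\circ)$.

It remains to exclude both inclusions holding together. The map $z\mapsto(\eta(z),z-b\eta(z))$ continuously parametrizes the closed graph of $\partial h$, and $Z$ has full support. So the first inclusion implies that multiplication by $\lambda$ maps every interval $\partial h^*(s)$ into itself.

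For $s$ in the interior of the domain of $h^*$, this interval is nonempty and compact. Since $\lambda\ne1$, it contains $0$. Hence $h^*$ is flat. The second inclusion likewise makes $\ell^*$ flat, contradicting the Assumption. ∎

**Lemma D.2.** W.h.p. $F$ has a minimizer, and $\min F=\min F_R=V+o(1)$. For every sufficiently small $\epsilon>0$, there is $c>0$ such that, w.h.p., the set $\mathcal C=\{F_R<V+c\}$:

- lies in the shell $\bigl|\|x\|-\sigma\bigr|<\epsilon$;
- has squared diameter at most $16\sigma\epsilon$;
- contains every minimizer of $F$.

For each sufficiently large fixed $k$, it also contains the iterate $x^k$ of SMP(0) w.h.p.

*Proof.* Take $\epsilon<\min(\sigma,\tau,R-\sigma,R-\tau)$. By Lemma D.1, we can choose $c$ so that $\mathcal C$ misses the spheres of radii $\sigma\pm\epsilon$, and $\mathcal D=\{G_R>V-c\}$ misses those of radii $\tau\pm\epsilon$.

By Theorem 4.2, $p_k,q_k\to1$. For large $k$, Proposition 3.1 and Lemma B.1 place $x^k$ in $\mathcal C$ and $r^k$ in $\mathcal D$, each between the corresponding spheres. Both sets are convex, so they lie in these shells. For $x,x'\in\mathcal C$, the midpoint also lies in $\mathcal C$. The parallelogram law gives

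$$\|x-x'\|^2\le4(\sigma+\epsilon)^2-4(\sigma-\epsilon)^2=16\sigma\epsilon.$$

By Fenchel duality, $\mathcal L$ has a saddle point $(\tilde x,\tilde r)$ on the product of the two balls of radius $R$. It satisfies

$$G_R(r^k)\le G_R(\tilde r)=\mathcal L(\tilde x,\tilde r)=F_R(\tilde x)\le F_R(x^k).$$

Thus $\tilde x\in\mathcal C$ and $\tilde r\in\mathcal D$, and both are interior to their balls. By convexity they form an unrestricted saddle point, with value $\min F=\min F_R$. Letting $k$ grow in Lemma B.1 shows that this value is $V+o(1)$. Every minimizer of $F$ lies in $\mathcal C$, because $F_R\le F$. ∎

## Appendix E. Proofs of Theorems 4.1 and 4.3

### E.1 Proof of Theorem 4.1

Let $x^k,r^k$ be the iterates of SMP(0). We claim that, for all fixed $j\le t$ and $k$,

$$\|P_{\mathcal V_j}x^k\|^2\le\sigma^2p_j+o(1),\qquad\|P_{\mathcal U_j}r^k\|^2\le\tau^2q_j+o(1).$$

We use induction on $j$, for all $k$ at once. The first bound holds for $k=0$ because $\|x^0\|^2=\sigma^2p_0+o(1)$. For $k\ge1$, it follows from (9), (7) and the second bound at $j-1$. When $j=0$, use $\mathcal U_{-1}=\{0\}$ instead. The second bound at $j$ then follows from (9) and (6).

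The output $x$ of the arbitrary algorithm lies in $\mathcal V_t$. For $k\ge t$,

$$\|x-x^k\|^2\ge\|x^k\|^2-\|P_{\mathcal V_t}x^k\|^2\ge\sigma^2(p_k-p_t)-o(1).$$

Proposition 3.1 gives $\|x^t-x^k\|^2=\sigma^2(p_k-p_t)+o(1)$. By Lemma D.2, $\|x^k-x^\star\|^2\le16\sigma\epsilon$ w.h.p. for all minimizers, once $k$ is large. Apply the triangle inequality, let $k\to\infty$, and then let $\epsilon\to0$. ∎

### E.2 Proof of Theorem 4.3(1)

Let $x\in\mathcal V_t$ be the output. If $\|x\|<\sigma/2$, Lemma D.2 gives a gap bounded below by a positive constant independent of $t$. So assume $\|x\|\ge\sigma/2$. With $p_j$ taken at $\delta=0$, put

$$S_j=1+m+\dots+m^j,\qquad\gamma=\frac{1-p_t}{4S_t}.$$

*Constructing a certificate.* Choose a primal query $v_+$ from round $t+1$ and a dual query $u_+$ from round $t$. For $v\in\mathcal V_t$ with $\|v\|\le\sigma$ and $u\in\mathcal U_{t-1}$ with $\|u\|\le\tau$, define

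$$\tilde v=v+\sqrt{\sigma^2-\|v\|^2}\,v_+,\qquad\tilde u=u+\sqrt{\tau^2-\|u\|^2}\,u_+,$$

$$r=\psi(\Gamma\tilde v),\qquad x'=\eta(\Lambda\tilde u),\qquad\hat v=P_{\mathcal V_t}x'+\gamma\sigma\frac{x}{\|x\|},\qquad\hat u=P_{\mathcal U_{t-1}}r.$$

Project $\hat v$ and $\hat u$ radially onto the balls of radii $\sigma$ and $\tau$. This defines a continuous self-map of a compact convex set. By Brouwer's theorem it has a fixed point $(v,u)$. The estimates of Lemma A.2 are uniform, so they apply at this point.

*The radial projections are inactive.* Put $\beta_j=\|P_{\mathcal V_j}\hat v\|^2/\sigma^2$ for $j\le t$. Radial projection only shrinks a vector. Therefore (6), (7), the triangle inequality and $\gamma\le1$ give

$$\beta_0\le p_0+3\gamma+o(1),\qquad\beta_j\le f(\min\{\beta_{j-1},1\})+3\gamma+o(1).$$

Since $f$ is nondecreasing and $m$-Lipschitz on $[0,1]$, induction yields

$$\beta_j\le p_j+3\gamma S_j+o(1)\le1-\tfrac14(1-p_t)+o(1).$$

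Thus $\|\hat v\|<\sigma$ w.h.p. By (6) and strict monotonicity of $\Psi$, also $\|\hat u\|<\tau$ w.h.p. Hence $v=\hat v$ and $u=\hat u$.

*Evaluating the certificate.* By (5),

$$\langle r,\Gamma x\rangle=b\langle\tilde v,x\rangle+o(1)\|x\|=b\langle x',x\rangle+(b\gamma\sigma+o(1))\|x\|.$$

Both $P_{\mathcal U}r-u$ and $\tilde u-u$ lie in $\mathcal U\cap\mathcal U_{t-1}^\perp$. By (4),

$$\langle r,\Lambda^*x\rangle=\langle\Lambda P_{\mathcal U}r,x\rangle=\langle\Lambda\tilde u,x\rangle+o(1)\|x\|.$$

Put $s'=\Lambda\tilde u-bx'$. Then (3) gives

$$\langle r,Ax\rangle=-\langle s',x\rangle+(b\gamma\sigma+o(1))\|x\|.$$

Since $\|r\|=\tau+o(1)<R$ w.h.p., we may use $r$ in the definition of $F_R$:

$$F_R(x)\ge-h^*(s')-\ell^*(r)+(b\gamma\sigma-o(1))\|x\|.$$

We have $\|\tilde u\|=\tau$ and $\|\tilde v\|=\sigma$ exactly. By Lemma A.2(a) and (10), the first two terms sum to $V+o(1)$. Using Lemma D.2,

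$$F_R(x)-\min F\ge\tfrac12b\gamma\sigma^2-o(1)=\frac{b\,e_t}{8S_t}-o(1).\qquad∎$$

### E.3 Proof of Theorem 4.3(2)

For $\delta>0$, let $p_*=\lim_kp_k$ and $\Delta=1-f'(p_*)$. Lemma C.1 gives $1-p_*\le\Delta^2/c_0^2$, and also $f(p_0)>p_0$. The fixed-point equation for $p_*$ gives

$$f(p_*)-p_*=\bigl(1-(1-\delta)^2\bigr)\bigl(f(p_*)-p_0\bigr)\ge\delta\bigl(f(p_0)-p_0\bigr).$$

On the other hand, convexity gives

$$f(p_*)-p_*=\int_{p_*}^1(1-f'(p))\,dp\le(1-p_*)\Delta\le\Delta^3/c_0^2.$$

Hence $\Delta\ge c_1\delta^{1/3}$ for a constant $c_1>0$. By convexity again, $p_{k+1}-p_k\le(1-\Delta)(p_k-p_{k-1})$, and so

$$q_t-q_{t-1}\le\Psi'(1)\exp\bigl(-c_1\delta^{1/3}(t-1)\bigr).$$

Take $K=12/c_1$. When $\delta=(K\log t/t)^3$, the right side is at most $\Psi'(1)t^{-6}$. Lemmas B.1 and D.2 give the claim. The finitely many $t$ with $\delta=1/2$ are absorbed into $C$. ∎

### E.4 Proof of Theorem 4.3(3)

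The map $\zeta(z)=z-a\psi(z)$ is nondecreasing and $1$-Lipschitz, and $\psi=\ell'\circ\zeta$. It follows that $\psi'\le L/(1+aL)<1/a$, so $m<1$.

The entries $z_i^t$ and $r_i^t$ are the means of $\zeta$ and $\ell'\circ\zeta$ under a Gaussian of variance $e_t$. Therefore $|\ell'(z_i^t)-r_i^t|\le L\sqrt{e_t}$.

Put $D=Ax^t-z^t=a(r^t-r^{t-1})$. Smoothness and Lemma B.1 give

$$F(x^t)\le V+\langle r^t,D\rangle+L\sqrt{\alpha e_t}\,\|D\|+\tfrac L2\|D\|^2+o(1).$$

By Proposition 3.1, both $\langle r^t,D\rangle$ and $\|D\|^2$ are $O(q_t-q_{t-1})+o(1)$. Finally,

$$q_t-q_{t-1}\le\Psi'(1)\,e_{t-1}/\sigma^2=O(e_t),$$

because $e_t/e_{t-1}\to m>0$. ∎
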